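\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{Popov}{Popov's Theorem}
\newtheorem*{Horm}{H\"ormander's Theorem}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathcal E}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Hol}{Hol}

\begin{document}

\title[Zeros on a ray with given upper density]{Entire functions with zeros of given upper density on a ray: the sharp Carlson theorem}
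\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\not\equiv0$ be an entire function of exponential type whose indicator diagram lies in a convex compact set $K$. We prove that the upper density of its zeros on any ray is at most twice the logarithmic capacity of $K$, and that this bound is attained for every $K$. In particular, exponentials with positive exponents of upper density $D$ are complete in a disk of radius $D/2$, and this radius cannot be increased. We also find the exact bounds for integer zeros, for real zeros of functions of given type, and for functions of an arbitrary order $\rho>0$.
\end{abstract}

\maketitle

\section{Introduction}

Given a non-empty convex compact set $K\subset\C$, put $H_K(z)=\max_{\xi\in K}\Re(\xi z)$. Let $\E(K)$ be the space of entire functions $f$ such that
\begin{equation}\label{norm}
\|f\|_\eps:=\sup_{z\in\C}|f(z)|\,e^{-H_K(z)-\eps|z|}<\infty\qquad\text{for every }\eps>0.
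\end{equation}
These are the functions of exponential type whose conjugate indicator diagram is contained in $K$. For $\rho>0$ we write $f\in\E_{\rho,\sigma}$ if $f$ is entire and $\log|f(z)|\le(\sigma+o(1))|z|^\rho$ as $z\to\infty$.

Let $\Lambda=(\lambda_j)$ be a non-decreasing sequence of positive numbers tending to infinity, and let $n(R)=\#\{j:\lambda_j\le R\}$. The {\sf upper $\rho$-density} of $\Lambda$ is
$$\overline D_\rho(\Lambda)=\limsup_{R\to\infty}\frac{n(R)}{R^\rho},$$
and $\overline D(\Lambda):=\overline D_1(\Lambda)$ is its {\sf upper density}. We define the {\sf critical density} of $K$ by
$$D(K):=\sup\bigl\{\overline D(\Lambda):\ \exists f\in\E(K)\setminus\{0\},\ f|_\Lambda=0\bigr\}.$$
Thus $D(K)$ is the least number such that every positive sequence of larger upper density is a uniqueness set for $\E(K)$.

\begin{rem}
A point repeated in $\Lambda$ is required to be a zero of at least the corresponding multiplicity. Nothing is assumed about the other zeros of $f$, which may lie anywhere in the plane.
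\end{rem}

If the limit $D=\lim n(R)/R$ exists, the question is settled by Carlson's theorem in its general form (see \cite[Chapter IV]{Levin}): $\Lambda$ fails to be a uniqueness set exactly when $K$ contains a vertical segment of length $2\pi D$. Without this regularity the picture is different, as the examples of Kahane and Rubel \cite{KR} and of Eremenko and Novikov \cite{EN} show. Rubel \cite{Rubel} proved that a set of positive integers can replace $\mathbb N$ in Carlson's theorem if and only if its upper density is $1$. Malliavin and Rubel \cite{MR} found the least possible growth along the imaginary axis of a function vanishing on a given positive sequence, with no restriction on the size of its type.

When the growth is restricted in all directions, Jensen's formula gives
\begin{equation}\label{Jensen}
D(K)\le \frac{e}{2\pi}\per K,
\end{equation}
where $\per K$ is the perimeter. See \cite{Khab,KKM} for completeness theorems of this kind. For a segment $K$ of length $2\sigma$, Eremenko and Yuditskii \cite{EY} found the sharp bound $1.508879\ldots\sigma$ for the upper density of \emph{all} zeros. For disks, the extremal problem with real exponents of given upper density was studied by Popov \cite{Popov99} and by Braichev and Sherstyukov \cite{BS11}. An exact result is known when no additional zeros are allowed.

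\begin{Popov}[\cite{Popov05}]
Let $0<\rho<1$. The least type with respect to the order $\rho$ of an entire function whose zeros are all positive and have upper $\rho$-density $\beta$ equals $\beta\max_{a>0}a^{-\rho}\log(1+a)$.
\end{Popov}

Extensions can be found in \cite{BS11,BS18,Popov09}, and subsequences of zeros are discussed in \cite{BSh}. For $\rho=1/2$ Popov's constant is $0.8047\ldots$. Together with \eqref{Jensen}, this places the least exponential type of a function vanishing on a positive sequence of upper density $1$ between $1/e=0.3678\ldots$ and $0.8047\ldots$. As far as we know, the exact value has not been found, and $D(K)$ has not been computed for any $K$ other than a point.

Our main result computes it for all $K$. By $\capa K$ we denote the logarithmic capacity (the transfinite diameter) of $K$.

\begin{theorem}\label{T1}
For every convex compact set $K$,
$$D(K)=2\capa K.$$
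The supremum defining $D(K)$ is attained by a strictly increasing sequence.
\end{theorem}

Capacity is invariant under rotations, so the same bound holds for the zeros on any ray. In the dual language the theorem reads as follows.

\begin{corollary}\label{C1}
Let $G$ be a bounded convex domain and let $D>0$. The system $(e^{\lambda\xi})_{\lambda\in\Lambda}$ is complete in $\Hol(G)$ for every strictly increasing positive sequence $\Lambda$ with $\overline D(\Lambda)=D$ if and only if $\capa\overline G\le D/2$.
\end{corollary}

The extremal sequences of Theorem \ref{T1} consist of tight clusters. For separated sequences capacity is replaced by another conformal invariant. If all vertical chords of $K$ are shorter than $2\pi$, then the exponential function is injective on $K$, and
$$G_K:=\overline\C\setminus e^K$$
is a simply connected domain containing $0$ and $\infty$. Let $d(K)$ be the hyperbolic distance between these two points in $G_K$, for the metric of curvature $-1$. We put $d(K)=0$ if $K$ is a point, and $d(K)=\infty$ if $K$ has a vertical chord of length $2\pi$.

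\begin{theorem}\label{T2}
Suppose that $\lambda_{j+1}-\lambda_j\ge1$ for all $j$, and that some $f\in\E(K)\setminus\{0\}$ vanishes on $\Lambda$. Then
$$\overline D(\Lambda)\le 1-e^{-d(K)}.$$
For every $K$, equality is attained by a set of positive integers.
\end{theorem}

This is a sharp quantitative form of Rubel's theorem. It yields a gap theorem for power series, in which the case $d(K)=0$ of a single singular point is classical (see \cite{Bieberbach}).

\begin{corollary}\label{C2}
Let $d(K)<\infty$, and let a non-constant power series $\sum_{n\ge0} a_nz^n$ continue analytically to $G_K$. Then the set $\{n:a_n\neq0\}$ has lower density at least $e^{-d(K)}$. For every such $K$ this bound is attained.
\end{corollary}

Finally, we solve the problem for radial growth of an arbitrary order. Put
\begin{equation}\label{S}
S(\rho):=\sup_{0<a<1}\frac{a^\rho\log(1/a)}{1-a^2}=\sup_{x>0}\frac{x\,e^{(1-\rho)x}}{2\sinh x}.
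\end{equation}
Note that $S(\rho)=1/2$ for all $\rho\ge1$, while Jensen's formula gives only the constant $1/(e\rho)$.

\begin{theorem}\label{T3}
Let $\rho,\beta>0$. If some $f\in\E_{\rho,\sigma}\setminus\{0\}$ vanishes on a positive sequence of upper $\rho$-density $\beta$, then
$$\sigma\ge S(\rho)\,\beta.$$
Equality is attained by a strictly increasing sequence.
\end{theorem}

Theorem \ref{T3} also settles the case of real exponents of both signs (Corollary \ref{C3}). The sharp radius of completeness for the systems $(e^{\pm\lambda\xi})_{\lambda\in\Lambda}$ with $\overline D(\Lambda)=1$ is $S(1/2)=0.7523\ldots$. Jensen's formula and Popov's theorem place it between $2/e=0.7357\ldots$ and $0.8047\ldots$.

In Section \ref{sec-upper} we prove the upper bounds in Theorems \ref{T1} and \ref{T2}. We apply the Poisson--Jensen formula in a domain which has a cusp at the origin and is built from the exterior conformal map of $K$. The convexity of $K$ makes the resulting weight monotone along the ray. Section \ref{sec-lower} contains the construction of extremal functions, Section \ref{sec-rho} the proof of Theorem \ref{T3}, and Section \ref{sec-ex} the corollaries and examples.

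Several ingredients come from earlier work. Testing a zero distribution against potentials of non-circular domains is a method used systematically by Khabibullin \cite{Khab}. Extremal distributions concentrated at the end of the counting interval occur in \cite{Popov05} and \cite{EY}. Lemma \ref{small} is close to the results of Pritsker and Varga \cite{PV} on approximation by weighted polynomials. The gluing of distant scales in Section \ref{sec-rho} is a device from Azarin's theory of limit sets \cite{Azarin}, also used in \cite{EN,EY}.

\section{Preliminaries}

We write $\D$ for the unit disk and $\Pi=\{p:\Re p>0\}$. The hyperbolic metric of $\Pi$ is $|dp|/\Re p$, so the distance between $1$ and $b>1$ equals $\log b$.

\subsection{Convex sets and their conformal invariants.}\label{prelim}
The following facts are standard; for conformal maps see \cite{Pommerenke}.

\begin{enumerate}[label={\bf\Alph*.}]
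\item If $K$ is not a point, there is a conformal map $\Psi_K$ of $\{|w|>1\}$ onto $\C\setminus K$ with $\Psi_K(w)=cw+O(1)$ at infinity, where $c=\capa K>0$.

\item Translating $K$ by $\xi_0$ multiplies $\E(K)$ by $e^{\xi_0z}$ and changes neither $\capa K$ nor $d(K)$. Also, $d(-K)=d(K)$.

\item We call a convex compact set $L$ a {\sf smooth hull} of $K$ if $K\subset\inte L$ and $\partial L$ is a regular analytic curve. For every $\eps>0$ there is a smooth hull inside $\inte(K+\eps\overline\D)$. To get one, replace the support function of $K$ by a Fej\'er mean of high order and add $\eps/2$.

\item For a smooth hull $L$, the Schwarz lemma gives $\capa L>\capa K$ and, if $d(K)<\infty$, also $d(L)>d(K)$. By the Carath\'eodory kernel theorem, $\capa L\to\capa K$ as $L$ shrinks to $K$. Likewise $d(L)\to d(K)$ if $d(K)<\infty$.
\end{enumerate}

\subsection{Two classical results.}\label{classical}
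Let $G$ be a convex domain and let $\Lambda$ consist of distinct points. By P\'olya's theorem and the Hahn--Banach theorem, the system $(e^{\lambda\xi})_{\lambda\in\Lambda}$ is incomplete in $\Hol(G)$ if and only if, for some convex compact set $K\subset G$, a non-zero function from $\E(K)$ vanishes on $\Lambda$ (see \cite{Levin,Khab}).

The next theorem is used only in Section \ref{sec-rho}.

\begin{Horm}[{\cite[Theorem 4.4.4]{Hormander}}]
Let $u$ be subharmonic in $\C$, and let $e^{-2u}$ be integrable near the origin. Then there is an entire function $f$ with $f(0)=1$ and
$$\int_\C|f(z)|^2e^{-2u(z)}(1+|z|^2)^{-3}\,dA(z)<\infty.$$
\end{Horm}

\section{Upper bound for the critical density}\label{sec-upper}

\subsection{An auxiliary map.}\label{aux}
Fix a smooth hull $L$ of $K$ and put $c=\capa L$. We treat Theorems \ref{T1} and \ref{T2} together, as Case I and Case II.

\smallskip
{\sf Case I.} Put $b=1$, $\kappa=8c$, and
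$$\zeta(p)=\Psi_L\Bigl(\frac{1+p}{1-p}\Bigr).$$
Then $\zeta$ maps $\Pi$ conformally onto $\overline\C\setminus L$. Near $p=1$,
\begin{equation}\label{poleI}
\zeta(p)=\frac{2c}{1-p}+O(1),\qquad \zeta'(p)=\frac{2c}{(p-1)^2}+O(1).
\end{equation}

{\sf Case II.} Here we assume that $d(L)<\infty$, so that $e^L$ is a closed Jordan domain with analytic boundary. Put $b=e^{d(L)}>1$ and $\kappa=2(b^2-1)$. Let $\psi$ be the conformal map of $\Pi$ onto $G_L$ with $\psi(1)=\infty$ and $\psi(b)=0$. Near the imaginary axis let $\zeta$ be the branch of $\log\psi$ which maps this axis into $\partial L$. Its derivative $\zeta'=\psi'/\psi$ is meromorphic in $\Pi$. The only poles of $\zeta'$ are simple ones at $1$ and $b$, with residues $-1$ and $+1$ respectively.

\smallskip
In both cases, by the reflection principle, $\zeta$ is holomorphic and univalent in a neighborhood of the circle $i\R\cup\{\infty\}$. It maps this circle onto $\partial L$, and the side facing $\Pi$ to the exterior of $L$. Therefore:
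\begin{itemize}
\item $\zeta'$ has no zeros in $\Pi\cup i\R$, and has a zero of order exactly $2$ at $\infty$;
\item as $y$ increases, $\zeta(iy)$ runs along $\partial L$ counterclockwise, and $\zeta'(iy)$ is an outer normal to $L$ at $\zeta(iy)$.
\end{itemize}
Since $L$ is convex, this normal turns counterclockwise:
\begin{equation}\label{convex}
\Re\frac{\zeta''(iy)}{\zeta'(iy)}=\frac{d}{dy}\arg\zeta'(iy)\ge0.
\end{equation}

We now define
\begin{equation}\label{phi}
\omega(p):=\frac{\kappa}{(p^2-1)(p^2-b^2)},\qquad \varphi(p):=\frac{\omega(p)}{\zeta'(p)}.
\end{equation}
In $\Pi$ the poles of $\omega$ and $\zeta'$ cancel. Hence $\varphi$ is holomorphic in a neighborhood of $\overline\Pi:=\Pi\cup i\R\cup\{\infty\}$, and its only zero in $\overline\Pi$ is a double zero at $\infty$. In Case I we have $\omega(p)\sim2c(p-1)^{-2}$ at $p=1$. In Case II the residues of $\omega$ at $1$ and $b$ are $-1$ and $1/b$. So in both cases
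\begin{equation}\label{values}
\varphi(1)=1,\qquad\varphi(b)=1/b.
\end{equation}
Since $\omega(iy)>0$, the number $\overline{\varphi(iy)}$ is a positive multiple of the outer normal $\zeta'(iy)$. Consequently,
\begin{equation}\label{support}
H_L(\varphi(iy))=\Re\bigl(\zeta(iy)\varphi(iy)\bigr),\qquad y\in\R.
\end{equation}

\subsection{Preparatory lemmas.}

\begin{lemma}\label{path}
There is a smooth path $p:(0,1]\to\Pi$ such that
$$\varphi(p(t))=t,\qquad p(1)=1,\qquad p(1/b)=b,$$
and the function $V(t):=\Re p(t)$ satisfies $V'(t)<0$ on $(0,1]$.
\end{lemma}

\begin{proof}
The function
$$g:=-\frac{\varphi'}{\varphi}=\frac{\zeta''}{\zeta'}-\frac{\omega'}{\omega}$$
is holomorphic on $\overline\Pi$, and $g(p)\sim2/p$ at infinity. On the imaginary axis $\omega'/\omega$ is purely imaginary, so $\Re g\ge0$ there by \eqref{convex}. The minimum principle gives $\Re g>0$ in $\Pi$.

Next we check that $\varphi$ is univalent in $\Pi$. A holomorphic branch of $\log\varphi$ is injective, because the mean of its derivative $-g$ over any segment in $\Pi$ has negative real part. On the imaginary axis we have $\frac d{dy}\arg\varphi(iy)=-\Re g(iy)\le0$. At infinity, $\arg\varphi(p)=\mathrm{const}-2\arg p+o(1)$. Hence all boundary and limit values of the harmonic function $\arg\varphi$ lie in a closed interval of length $2\pi$. Its values in $\Pi$ lie in the interior of this interval, and so $\varphi$ is injective.

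Now solve the equation
$$p'(t)=-\frac1{t\,g(p(t))},\qquad p(1)=1,$$
for decreasing $t$. Along the solution $\frac d{dt}\log\varphi(p(t))=1/t$, so $\varphi(p(t))=t$. Also $V'=-t^{-1}\Re(1/g)<0$, and thus $\Re p(t)\ge1$. Since $\varphi(\infty)=0$, the solution stays in a compact subset of $\Pi$ as long as $t$ is bounded away from $0$. Therefore it exists on all of $(0,1]$. Finally, $p(1/b)=b$ by \eqref{values} and univalence.
\end{proof}

\begin{lemma}\label{integral}
Put $\displaystyle I:=\frac1{2\pi}\int_\R H_L(\varphi(iy))\,dy$. Then $I=2c$ in Case I, and $\displaystyle I=\int_{1/b}^1V(t)\,dt$ in Case II.
\end{lemma}

\begin{proof}
Let $\Phi$ be the primitive of $\varphi$ on $\overline\Pi$ with $\Phi(\infty)=0$. We use \eqref{support}, integrate by parts, and close the contour clockwise in $\Pi$:
$$I=\Re\frac1{2\pi i}\int_{-i\infty}^{i\infty}\zeta\varphi\,dp
=-\Re\frac1{2\pi i}\int_{-i\infty}^{i\infty}\zeta'\Phi\,dp
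=\Re\sum_{\Pi}\operatorname{Res}\,(\zeta'\Phi).$$
In Case I the only residue is $2c\,\varphi(1)=2c$, by \eqref{poleI}. In Case II the sum of the residues is $\Phi(b)-\Phi(1)$. Integrating $\varphi$ along the path of Lemma \ref{path}, we get
$$\Phi(b)-\Phi(1)=-\int_{1/b}^1t\,p'(t)\,dt=-\Bigl[t\,p(t)\Bigr]_{1/b}^1+\int_{1/b}^1p(t)\,dt=\int_{1/b}^1p(t)\,dt.$$
It remains to take real parts.
\end{proof}

\begin{proposition}\label{weighted}
If $f\in\E(K)\setminus\{0\}$ vanishes on $\Lambda$, then
\begin{equation}\label{main}
\sum_{\lambda_j\le R}V(\lambda_j/R)\le IR+O(\sqrt R),\qquad R\to\infty.
\end{equation}
\end{proposition}

\begin{proof}
After division by a monomial we may assume that $f(0)=1$. Since $K\subset\inte L$, there is a constant $C$ such that
\begin{equation}\label{bound}
\log|f(z)|\le H_L(z)+C\min(1,|z|),\qquad z\in\C.
\end{equation}
The function $F(p)=f(R\varphi(p))$ is holomorphic on $\overline\Pi$, and $F(p)=1+O(p^{-2})$ at infinity. Let $p_k$ be its zeros in $\Pi$; there are finitely many of them. The Poisson--Jensen formula at a large point $x>0$ reads
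$$\log|F(x)|=\sum_k\log\Bigl|\frac{x-p_k}{x+\overline{p}_k}\Bigr|+\frac x\pi\int_\R\frac{\log|F(iy)|}{x^2+y^2}\,dy.$$
Multiplying by $x$ and letting $x\to\infty$, we obtain
\begin{equation}\label{trace}
\sum_k\Re p_k=\frac1{2\pi}\int_\R\log|F(iy)|\,dy.
\end{equation}
The points $p(\lambda_j/R)$ with $\lambda_j\le R$ occur among the $p_k$, multiplicities included. So the left-hand side of \eqref{trace} is at least the sum in \eqref{main}. By \eqref{bound}, the right-hand side is at most
$$IR+\frac C{2\pi}\int_\R\min\bigl(1,R|\varphi(iy)|\bigr)\,dy=IR+O(\sqrt R),$$
because $|\varphi(iy)|=O\bigl((1+y^2)^{-1}\bigr)$.
\end{proof}

\subsection{Proof of the upper bounds in Theorems \ref{T1} and \ref{T2}.}
In Case I we have $V\ge V(1)=1$. Hence \eqref{main} and Lemma \ref{integral} give $\overline D(\Lambda)\le2\capa L$. Letting $L$ shrink to $K$, we get $\overline D(\Lambda)\le2\capa K$.

Now let $\lambda_{j+1}-\lambda_j\ge1$. If $d(K)=\infty$, the required inequality $\overline D(\Lambda)\le1$ is trivial. Otherwise we use Case II. Since $V$ decreases and $V(1/b)=b$,
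$$V(t)\ge\min(V(t),b)=b-\int_{1/b}^1\mathbf 1_{\{s<t\}}|V'(s)|\,ds,\qquad 0<t\le1.$$
We sum over $t=\lambda_j/R\le 1$ and use the estimate $n(R)-n(sR)\le(1-s)R+1$:
$$\sum_{\lambda_j\le R}V(\lambda_j/R)\ge b\,n(R)-R\int_{1/b}^1(1-s)|V'(s)|\,ds-(b-1).$$
By integration by parts and Lemma \ref{integral}, the last integral equals $b-1-I$. Comparing with \eqref{main}, we see that $I$ cancels:
$$b\,n(R)\le(b-1)R+O(\sqrt R).$$
Thus $\overline D(\Lambda)\le1-e^{-d(L)}$. It remains to let $L$ shrink to $K$. \hfill$\Box$

\begin{rem}
For sequences with $\lambda_{j+1}-\lambda_j\ge h>0$, a dilation turns Theorem \ref{T2} into the sharp bound $\overline D(\Lambda)\le\bigl(1-e^{-d(hK)}\bigr)/h$.
\end{rem}

\section{Lower bound for the critical density}\label{sec-lower}

By Property B in Subsection \ref{prelim}, we may assume that $0\in K$. If $d(K)=\infty$, equality in Theorem \ref{T2} is attained by $\Lambda=\mathbb N$ and $f(z)=e^{\xi_0z}\sin\pi z$, where $\xi_0$ is the midpoint of a vertical chord of length $2\pi$. So in Case II we assume that $d(K)<\infty$.

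For a positive integer $R$ we define a space $\mathcal P_R$ of entire functions of $\xi$:
\begin{align*}
&\text{Case I:}&&\mathcal P_R=\{e^{R\xi}Q(\xi):\ Q\text{ a polynomial},\ \deg Q\le\delta R\},&&\delta:=2\capa K;\\
&\text{Case II:}&&\mathcal P_R=\operatorname{span}\{e^{n\xi}:\ n\in\mathbb N,\ \alpha R\le n\le R\},&&\alpha:=e^{-d(K)}.
\end{align*}
For a smooth hull $L$, with $d(L)<\infty$ in Case II, we keep the notation of Subsection \ref{aux}. By Property D,
\begin{equation}\label{strict}
\delta<2c\quad\text{in Case I},\qquad\alpha b>1\quad\text{in Case II}.
\end{equation}

\subsection{Preparatory lemmas.}

\begin{lemma}\label{small}
There is $\gamma=\gamma(K,L)>0$ such that, for all $R$ and all $P\in\mathcal P_R$,
$$|P(0)|\le e^{-\gamma R}\max_L|P|.$$
\end{lemma}

\begin{proof}
Let $\max_L|P|=1$, and put $U=R^{-1}\log|P|$. This function is subharmonic in $\C$ and non-positive on $L$.

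In Case I put
$$v(p)=\Re\frac{4cp}{1-p^2}+\delta\log\Bigl|\frac{p+1}{p-1}\Bigr|.$$
We have $U(\xi)\le\Re\xi+\delta\log|\xi|+O(1)$ at infinity. So, by \eqref{poleI}, the function $U(\zeta(p))-v(p)$, which is subharmonic in $\Pi\setminus\{1\}$, is bounded above near $1$. Since $v=0$ on $\partial\Pi$, the maximum principle gives $U\circ\zeta\le v$ in $\Pi$.

In Case II write $P(\xi)=Q(e^\xi)$. Here $Q$ is a polynomial of degree at most $R$ with a zero of order at least $\alpha R$ at the origin. Put
$$v(p)=\log\Bigl|\frac{p+1}{p-1}\Bigr|-\alpha\log\Bigl|\frac{p+b}{p-b}\Bigr|.$$
The function $R^{-1}\log|Q(\psi(p))|-v(p)$ is subharmonic in $\Pi\setminus\{1,b\}$, bounded above near $1$ and $b$, and non-positive on $\partial\Pi$. Hence $U\circ\zeta\le v$ in the part of $\Pi$ where $\zeta$ is defined.

In both cases
$$v(1/q)=-\eta\Re q+O(|q|^2),\qquad q\to0,$$
where $\eta=4c-2\delta$ in Case I and $\eta=2(\alpha b-1)$ in Case II. By \eqref{strict}, $\eta>0$.

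The map $q\mapsto\zeta(1/q)$ is conformal in a disk $|q|\le r_0$, and it takes the left half of this disk into $L$. So the subharmonic function $\widetilde U(q)=U(\zeta(1/q))$ satisfies
$$\widetilde U(q)\le-\eta\max(\Re q,0)+C|q|^2,\qquad|q|\le r_0,$$
with $r_0$ and $C$ independent of $P$ and $R$. Let $r<r_0$. The mean of $\max(\Re q,0)$ over the circle $|q|=r$ is $r/\pi$, and the Poisson kernel of this circle is at least $1/3$ at points with $|q|\le r/2$. Therefore
$$\widetilde U(q)\le Cr^2-\frac{\eta r}{3\pi},\qquad|q|\le r/2.$$
Fix $r$ so small that the right-hand side is a negative number $-\gamma_1$. Then $U\le-\gamma_1$ on a fixed arc of $\partial L$, and $U\le0$ on the rest of $\partial L$. Hence $U(0)\le-\gamma$, where $\gamma$ is $\gamma_1$ times the harmonic measure of this arc in $\inte L$ at the origin.
\end{proof}

\begin{lemma}\label{factor}
For every $\eps>0$ there is $\gamma>0$ with the following property. For each positive integer $R$ there is a polynomial $h_R$ with $\|h_R-1\|_\eps\le2e^{-\gamma R}$ which vanishes
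\begin{itemize}
\item at more than $\delta R$ distinct points of $(R-1,R]$ in Case I;
\item at all integers of $[\alpha R,R]$ in Case II.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a smooth hull $L\subset W:=\inte(K+\eps\overline\D)$, with $d(L)<\infty$ in Case II. By Lemma \ref{small} and the Hahn--Banach theorem, there is a complex measure $\nu$ on $L$ of total variation at most $e^{-\gamma R}$ such that $\int P\,d\nu=P(0)$ for all $P\in\mathcal P_R$. Put
$$g(z)=\int_Le^{z\xi}\,d\nu(\xi).$$
Then $\|g\|_\eps\le e^{-\gamma R}$. In Case I, taking $P(\xi)=\xi^je^{R\xi}$, we see that $1-g$ has a zero of order at least $\lfloor\delta R\rfloor+1$ at $R$. In Case II, taking $P(\xi)=e^{n\xi}$, we see that $1-g$ vanishes at the integers of $[\alpha R,R]$.

We now replace $g$ by a polynomial. Let $X$ be the Banach space of entire functions with finite norm $\|\cdot\|_\eps$. It contains the polynomials, because $0\in K$. Let $X_0$ be their closure. If the disk $|\xi-\xi_0|\le r$ lies in $W$, then $\|z^je^{\xi_0z}\|_\eps\le j!\,r^{-j}$. So $\xi\mapsto e^{\xi z}$ is a holomorphic map from $W$ to $X$. Its Taylor coefficients at $\xi=0$ are polynomials, and $W$ is connected. By the identity theorem in $X/X_0$, all its values lie in $X_0$. Hence $g\in X_0$.

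Choose polynomials $g_l\to g$ in $X$. The finitely many values and derivatives of $g$ prescribed above are continuous functionals on $X$. So, after adding to $g_l$ an interpolation polynomial of fixed degree which tends to $0$, we may assume that $1-g_l$ has the same prescribed zeros as $1-g$. For large $l$ we have $\|g_l\|_\eps<2e^{-\gamma R}$, and we put $h_R=1-g_l$.

In Case I we finally replace the factor $(z-R)^{\lfloor\delta R\rfloor+1}$ of $h_R$ by a product of distinct linear factors with zeros slightly to the left of $R$. A sufficiently small change preserves the strict inequality for the norm.
\end{proof}

\subsection{Proof of sharpness in Theorems \ref{T1} and \ref{T2}.}
We construct polynomials $f_k$ inductively, starting from $f_0=1$. Given $f_{k-1}$, there is a constant $C_k$ such that
$$\|f_{k-1}h\|_{1/k}\le C_k\|h\|_{1/(2k)}$$
for all entire $h$. Apply Lemma \ref{factor} with $\eps=1/(2k)$. For a sufficiently large integer $R_k>R_{k-1}$, the polynomial $f_k:=f_{k-1}h_{R_k}$ satisfies
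$$\|f_k-f_{k-1}\|_{1/k}\le4^{-k}.$$
The norms \eqref{norm} increase as $\eps$ decreases. So the sequence $(f_k)$ converges in each of them to a function $f\in\E(K)$. Moreover, $|f(0)-1|\le\sum_{k\ge1}4^{-k}<1$, and thus $f(0)\ne0$.

Let $\Lambda$ be the union over $k$ of the sets of zeros of $h_{R_k}$ listed in Lemma \ref{factor}. Then $f$ vanishes on $\Lambda$. In Case I we have $n(R_k)\ge\delta R_k$. In Case II the set $\Lambda$ consists of positive integers, and $n(R_k)\ge(1-\alpha)R_k$. Together with the upper bounds of Section \ref{sec-upper}, this gives $\overline D(\Lambda)=2\capa K$ in Case I and $\overline D(\Lambda)=1-e^{-d(K)}$ in Case II. Theorems \ref{T1} and \ref{T2} are proved. \hfill$\Box$

\section{Entire functions of order $\rho$}\label{sec-rho}

\subsection{Lower bound for the type.}\label{rho-lower}
For $0<a<1$ put
$$\varphi_a(s)=\frac sa\Bigl(\frac{1-a^2}{1-as}\Bigr)^{2/\rho},\qquad|s|<1/a.$$
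This function increases from $0$ to $1$ on $[0,a]$. The mean of $|\varphi_a|^\rho$ over the unit circle equals
$$A:=a^{-\rho}(1-a^2).$$

Let $f\in\E_{\rho,\sigma}\setminus\{0\}$ vanish on $\Lambda$. As before, we may assume that $f(0)=1$. The function $f(R\varphi_a(s))$ has at least $n(R)$ zeros on $(0,a]$. Jensen's formula in $\D$ gives
$$n(R)\log(1/a)\le(\sigma+o(1))AR^\rho.$$
Hence $\sigma\ge\overline D_\rho(\Lambda)\log(1/a)/A$. Taking the supremum over $a$, we get the inequality in Theorem \ref{T3}.

\subsection{The extremal potential.}

\begin{lemma}\label{potential}
Let $m=1/S(\rho)$. There is a compactly supported function $w\ge0$, of class $C^1$ in $\C\setminus\{0,1\}$, such that
\begin{enumerate}[label={\rm(\roman*)}]
\item $w(z)=-m\log|z-1|+O(1)$ as $z\to1$;
\item $\Delta w\le\Delta|z|^\rho-2\pi m\delta_1$ in $\C\setminus\{0\}$, in the sense of distributions;
\item $w(z)+|z|\,|\nabla w(z)|\le C|z|^\rho$ for $0<|z|\le1/2$.
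\end{enumerate}
\end{lemma}

\begin{proof}
We define $w$ in a bounded domain $\Omega\ni1$ and extend it by zero. In $\Omega\setminus\{0\}$, the function $|z|^\rho-w-m\log|z-1|$ will be harmonic. On the smooth curve $\partial\Omega\setminus\{0\}$, both $w$ and $\nabla w$ will vanish. These properties imply (i), (ii) and the $C^1$ regularity.

\smallskip
{\sf The case $\rho\ge1$.} Here $m=2$. The map $z=(1+s)^{2/\rho}$ is univalent on $\overline\D\setminus\{-1\}$. Let $\Omega$ be the image of $\D$, and put
$$w=|s|^2-1-2\log|s|\ge0.$$
This function vanishes to second order on $|s|=1$, and
$$|z|^\rho-w=2+2\Re s+2\log|s|,$$
which gives the required harmonicity. Near $z=0$ we have
$$1-|s|\le|1+s|=|z|^{\rho/2},\qquad|ds/dz|=\tfrac\rho2|z|^{\rho/2-1}.$$
Since $w=O\bigl((1-|s|)^2\bigr)$ and $|\nabla_sw|=O(1-|s|)$ there, (iii) follows.

\smallskip
{\sf The case $\rho<1$.} The supremum in \eqref{S} is attained at some $a=e^{-x}\in(0,1)$. At this point
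\begin{equation}\label{crit}
m=\frac Ax,\qquad\frac1x=\rho+\frac{2a^2}{1-a^2}.
\end{equation}
It follows that
\begin{equation}\label{star}
\rho-\frac{2a}{1+a}=\frac1x-\frac1{\sinh x}>0.
\end{equation}
Therefore, for $|s|\le1$,
$$\Re\frac{s\varphi_a'(s)}{\varphi_a(s)}=1+\frac2\rho\Re\frac{as}{1-as}\ge1-\frac{2a}{\rho(1+a)}>0.$$
So $\varphi_a$ is starlike, and hence univalent, in a disk slightly larger than $\D$. Let $\Omega=\varphi_a(\D)$. For $z=\varphi_a(s)$ define $w$ by
\begin{equation}\label{w}
\frac wA=\frac{(1-a^2)|s|^\rho}{|1-as|^2}-\Re\frac{1+as}{1-as}-\frac1x\log\Bigl|\frac{s-a}{1-as}\Bigr|.
\end{equation}
The first term on the right equals $|z|^\rho/A$. So $|z|^\rho-w-m\log|z-1|$ is harmonic in $\Omega$. Near the origin, $|z|^\rho-w$ is harmonic and vanishes at $z=0$. Since $\rho<1$, this gives (iii).

Put $r=|s|$, $Y=|1-as|^2$ and $B=(1-a^2)(1-r^2)$. Then $|s-a|^2=Y-B$, and \eqref{w} becomes
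\begin{equation}\label{Yw}
\frac{Yw}A=(1-a^2)r^\rho-1+a^2r^2-\frac Y{2x}\log\Bigl(1-\frac BY\Bigr).
\end{equation}
At $r=1$ the right-hand side vanishes. Its radial derivative there is
$$\rho(1-a^2)+2a^2-\frac{1-a^2}x,$$
which is $0$ by \eqref{crit}. So $w$ and $\nabla w$ vanish on $\partial\Omega$.

It remains to prove that $w\ge0$. The function $-Y\log(1-B/Y)=\sum_{j\ge1}B^j/(jY^{j-1})$ decreases in $Y$. So for fixed $r$ the right-hand side of \eqref{Yw} is smallest at $s=-r$. It is thus enough to show that
$$T(r):=\frac{(1-a^2)r^\rho}{(1+ar)^2}-\frac{1-ar}{1+ar}-\frac1x\log\frac{r+a}{1+ar}\ge0,\qquad0\le r\le1.$$
We have $T(0)=T(1)=0$. Differentiating and using \eqref{crit}, we find
$$T'(r)=\frac{(1-a^2)\bigl(\rho(1+ar)-2ar\bigr)}{(r+a)(1+ar)^3}\,\Bigl[r^{\rho-1}(r+a)-1-ar\Bigr].$$
The fraction is positive by \eqref{star}. For $r=e^{-t}$ the bracket equals
$$2r^{\rho/2}\Bigl(a\sinh\bigl((1-\tfrac\rho2)t\bigr)-\sinh\tfrac{\rho t}2\Bigr).$$
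Since $1-\rho/2>\rho/2$, the ratio $\sinh\bigl((1-\frac\rho2)t\bigr)/\sinh\frac{\rho t}2$ increases in $t>0$. So, as $r$ runs from $0$ to $1$, the derivative $T'$ can change sign only once, from plus to minus. Hence $T\ge0$.
\end{proof}

\subsection{Proof of sharpness in Theorem \ref{T3}.}
Replacing $f(z)$ by $f(tz)$ multiplies both the type and the upper $\rho$-density of the zeros by $t^\rho$. So it suffices to treat $\sigma=1$, $\beta=m$.

Fix a smooth function $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Put $\chi_k(z)=\chi(k^{-1}\log|z|)$ for $k\ge1$. The derivatives of $\chi_k$ are supported in $e^{-2k}\le|z|\le e^{-k}$, and
$$|z|\,|\nabla\chi_k|+|z|^2|\Delta\chi_k|=O(1/k).$$
Since $\Delta|z|^\rho=\rho^2|z|^{\rho-2}$, properties (ii) and (iii) give
$$\Delta(\chi_kw)\le(1+C_1/k)\,\Delta|z|^\rho-2\pi m\delta_1$$
with $C_1$ independent of $k$. Put
$$w_k=\frac{\chi_kw}{1+C_1/k},\qquad m_k=\frac m{1+C_1/k}.$$
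Then $|z|^\rho-w_k$ is subharmonic in $\C$, and $w_k\ge0$ is supported in an annulus $e^{-2k}\le|z|\le M$.

Choose $R_k\to\infty$ so fast that the annuli $e^{-2k}R_k\le|z|\le MR_k$ are pairwise disjoint, $R_{k+1}>R_k+2$, $R_1>1$, and $m_kR_k^\rho>1$. Then
$$u(z)=|z|^\rho-\sum_{k\ge1}R_k^\rho\,w_k(z/R_k)$$
is subharmonic in $\C$. It satisfies $u\le|z|^\rho$ everywhere and $u=|z|^\rho$ near the origin. Near $R_k$,
$$u(z)=m_kR_k^\rho\log|z-R_k|+O(1).$$

Let $f$ be the function given by H\"ormander's theorem. The mean value inequality on unit disks shows that $f\in\E_{\rho,1}$. Convergence of the integral near $R_k$ forces $f$ to have there a zero of order $\nu_k>m_kR_k^\rho-1$.

To separate these zeros, choose distinct points $\lambda_{k,j}\in[R_k-2^{-k}/\nu_k,\,R_k]$, $1\le j\le\nu_k$, and put
$$\widetilde f(z)=f(z)\prod_{k,j}\frac{z-\lambda_{k,j}}{z-R_k}.$$
Since $\sum|R_k-\lambda_{k,j}|\le1$, this is a non-zero entire function, and $|\widetilde f|\le e|f|$ outside the disjoint disks $|z-R_k|<1$. By the maximum principle in these disks, $\widetilde f\in\E_{\rho,1}$. The sequence $(\lambda_{k,j})$ has upper $\rho$-density at least $\lim m_k=m$. By Subsection \ref{rho-lower}, its upper $\rho$-density is exactly $m$. \hfill$\Box$

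\section{Corollaries and examples}\label{sec-ex}

\subsection{Completeness of exponential systems.}

\begin{proof}[Proof of Corollary \ref{C1}]
Suppose that $\capa\overline G\le D/2$. Every convex compact set $K\subset G$ has $2\capa K<D$. So, by Theorem \ref{T1}, no non-zero function from $\E(K)$ vanishes on $\Lambda$, and the system is complete by Subsection \ref{classical}.

If $\capa\overline G>D/2$, a homothety with center in $G$ maps $\overline G$ onto a set $K\subset G$ with $2\capa K=D$. The extremal sequence of Theorem \ref{T1} for this $K$ gives an incomplete system.
\end{proof}

\begin{corollary}\label{C3}
Let $k\ge1$ be an integer, and let $\Lambda$ lie on the $k$ rays $\{z:z^k>0\}$. Suppose that
$$\limsup_{R\to\infty}R^{-\rho}\,\#\{j:|\lambda_j|\le R\}=\beta>0.$$
If some $f\in\E_{\rho,\sigma}\setminus\{0\}$ vanishes on $\Lambda$, then $\sigma\ge\beta S(\rho/k)/k$. Equality is attained by a sequence of distinct points invariant under the rotation by $2\pi/k$.

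In particular, for real exponents with $\rho=1$ and $\beta=2D$, the exponential system is complete in $\Hol(\{|\xi|<r\})$ for $r=S(1/2)D$, and no larger radius serves for all such systems.
\end{corollary}

\begin{proof}
Define $F$ by $F(z^k)=\prod_{l=0}^{k-1}f(e^{2\pi il/k}z)$. Then $F\in\E_{\rho/k,\,k\sigma}$, and $F$ vanishes on the positive sequence $(\lambda_j^k)$, whose upper $(\rho/k)$-density is $\beta$. Theorem \ref{T3} gives $k\sigma\ge\beta S(\rho/k)$.

Conversely, let $F$ be extremal in Theorem \ref{T3} for the order $\rho/k$ and the density $\beta/k$. Then $f(z)=F(z^k)$ gives equality. The last statement is the case $k=2$, combined with Subsection \ref{classical}.
\end{proof}

\begin{example}
For the disk of radius $\sigma$ we get $D(K)=2\sigma$, and for an ellipse $D(K)$ is the sum of the semi-axes. For a segment of length $2\sigma$ we get $D(K)=\sigma$, whatever its direction. By contrast, for sequences which have a density, the bound is $\sigma/\pi$ if the segment is vertical and $0$ otherwise. In general $2\pi\capa K\le\per K$, so the factor $e$ in \eqref{Jensen} can be replaced by $2$. Disks show that this factor is the best possible.
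\end{example}

\subsection{Gaps in power series.}

\begin{proof}[Proof of Corollary \ref{C2}]
Let $F$ be the continuation of the series to $G_K$. For a smooth hull $L$ close to $K$, put
$$f(z)=-\frac1{2\pi i}\int_{\partial L}F(e^\xi)\,e^{-z\xi}\,d\xi.$$
The integral does not depend on $L$, so $f\in\E(-K)$. Cauchy's formula in $G_K$ gives $f(n)=a_n$ for $n\ge1$. Since $F$ is not constant, $f\not\equiv0$. By Theorem \ref{T2}, the set $\{n:a_n=0\}$ has upper density at most $1-e^{-d(K)}$. This is the required bound.

Conversely, let $f\in\E(-K)$ be the extremal function of Section \ref{sec-lower}, so that $f(0)\ne0$. Let $\mathcal B$ be its Borel transform, which is holomorphic outside $-K$. For small $z$,
$$\sum_{n\ge0}f(n)z^n=\frac1{2\pi i}\int_{\partial(-L)}\frac{\mathcal B(\xi)}{1-ze^\xi}\,d\xi.$$
As $L$ shrinks to $K$, the right-hand side continues the series to $G_K$. The continuation vanishes at $\infty$ and not at $0$, so it is not constant. Its coefficients vanish on a set of upper density $1-e^{-d(K)}$.
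\end{proof}

\begin{example}
Let $K=[0,\log T]$ with $T>1$. The function $\sqrt{(z-T)/(z-1)}$ maps $G_K=\overline\C\setminus[1,T]$ onto $\Pi$ and sends $\infty$ and $0$ to $1$ and $\sqrt T$. So, if all singularities of a non-constant power series lie on $[1,T]$, its non-zero coefficients have lower density at least $T^{-1/2}$, and this is sharp.
\end{example}

\begin{example}
Let $K=[-i\theta,i\theta]$ with $0<\theta<\pi$, so that $e^K$ is an arc of the unit circle. Put $\tau=\tan\frac\theta2\cdot\frac{1+z}{1-z}$. The function $\sqrt{(1+i\tau)/(1-i\tau)}$ maps $G_K$ onto $\Pi$ and sends $0$ and $\infty$ to $e^{i\theta/2}$ and $e^{-i\theta/2}$. Hence
$$e^{-d(K)}=\frac{1-\sin(\theta/2)}{1+\sin(\theta/2)}=\tan^2\frac{\pi-\theta}4.$$
Thus the positive integer zeros of a non-zero function from $\E([-i\theta,i\theta])$ have upper density at most $1-\tan^2\frac{\pi-\theta}4$, and this value is attained.
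\end{example}

\end{document}
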